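# A Dimension Gap for Thin Subgroups of $\mathrm{SL}_n(\mathbb Z)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Zariski-dense subgroup of $\mathrm{SL}_n(\mathbb Z)$ has finite index as soon as its virtual homological dimension exceeds $\frac{9}{20}n^2+2n$. Thus, asymptotically, a thin subgroup has at most nine tenths of the dimension of the ambient lattice. The same bound holds, with no density assumption, for every subgroup that does not contain $\mathbb Z^2$, and in particular for Gromov-hyperbolic subgroups.

## 1. Introduction

A subgroup of $\mathrm{SL}_n(\mathbb Z)$ is *thin* if it is Zariski-dense and of infinite index [Sar14]. We do not require it to be finitely generated. Thin groups are now known to have many isomorphism types. Using Vinberg's linear reflection groups, Audibert, Douba, Lee and Marquis [ADLM25] showed that every irreducible right-angled Coxeter group of rank at least $3$ is virtually thin in all large dimensions. They also found thin fundamental groups of closed aspherical $p$-manifolds in $\mathrm{SL}_n(\mathbb Z)$ whenever $p\geq 4$ and $n\geq 2p$.

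Much less is known in the opposite direction: how large can a thin group be? By Borel and Serre [BS73], $\mathrm{SL}_n(\mathbb Z)$ has virtual (co)homological dimension $n(n-1)/2$. In a cocompact lattice, every subgroup of infinite index has smaller dimension than the lattice [Str77]. This fails in $\mathrm{SL}_n(\mathbb Z)$, where the upper unitriangular group already has full dimension. For Zariski-dense subgroups the problem goes back at least to Long and Reid [LR11], who asked whether $\mathrm{SL}_3(\mathbb Z)$ contains a finite-volume hyperbolic $3$-manifold group. A closed example would be a thin group of full dimension.

Our main result shows that, for large $n$, thin groups miss full dimension by a definite proportion. We write $\operatorname{vhd}$ for virtual homological dimension. A *transvection* is a unipotent matrix $u$ such that $u-1$ has rank one.

**Theorem 1.1.** *Let $\Lambda$ be any subgroup of $\mathrm{SL}_n(\mathbb Z)$. If*
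$$\operatorname{vhd}(\Lambda)>\tfrac{9}{20}n^2+2n,$$
*then $\Lambda$ contains two transvections that generate a copy of $\mathbb Z^2$.*

The quadratic coefficient cannot be lowered below $1/4$. Indeed, the integer points of a split orthogonal group contain no transvections and have dimension $n^2/4+O(n)$.

### 1.1. Applications to thin subgroups of $\mathrm{SL}_n(\mathbb Z)$

Together with a theorem of Venkataramana, Theorem 1.1 gives the gap of the title.

**Theorem 1.2.** *Let $n\geq3$ and let $\Lambda<\mathrm{SL}_n(\mathbb Z)$ be Zariski-dense. Then either $\Lambda$ has finite index, so that $\operatorname{vhd}(\Lambda)=n(n-1)/2$, or*
$$\operatorname{vhd}(\Lambda)\leq\tfrac{9}{20}n^2+2n .$$

The virtual cohomological dimension exceeds $\operatorname{vhd}$ by at most one. So, up to a linear error, no Zariski-dense subgroup has its dimension in the top tenth of the possible range unless it has finite index.

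**Corollary 1.3.** *Let $n\geq 3$ and $\Lambda<\mathrm{SL}_n(\mathbb Z)$. Then $\operatorname{vhd}(\Lambda)\leq\frac9{20}n^2+2n$ in each of the following cases:*

1. *$\Lambda$ does not contain $\mathbb Z^2$; for instance, $\Lambda$ is Gromov-hyperbolic;*
2. *$\Lambda$ is Zariski-dense and is the fundamental group of a closed aspherical manifold.*

These statements have content only for $n>50$. In particular, they do not decide the question of Long and Reid. We do not claim that the constant $9/20$ is optimal, and we know of no thin groups whose dimension grows faster than linearly in $n$.

### 1.2. Relation to previous work

Kapovich [Kap09] bounded the homological dimension of a Kleinian group in terms of its critical exponent, using the natural maps of Besson, Courtois and Gallot [BCG99]. Connell, McReynolds and Wang replaced these maps by a gradient flow [CMW23] and applied it in higher rank [CMW25]. Section 4 uses their method, with a different potential.

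The growth gap available for general infinite-covolume subgroups comes from property (T) [Oh02, Qui03, LO24]. In $\mathrm{SL}_n(\mathbb R)$ it saves only a fraction $O(1/n)$ of the growth of a lattice, and it leads to a dimension gap of the order of the rank. For subgroups of $\mathrm{SL}_n(\mathbb Z)$, a gap of $n-1$ below the dimension of the symmetric space is already given by Borel and Serre. We are not aware of a published bound below $n(n-1)/2$ for thin subgroups.

Two further ingredients give a gap of order $n^2$. The first is that $L^2(\Lambda\backslash\mathrm{SL}_n(\mathbb R))$ has no component of small rank, in the sense of Howe [How82] and Scaramuzzi [Sca90]. The notion of rank and its use in bounding matrix coefficients are theirs, and the statement is reminiscent of Li's theorem that there are no singular cusp forms [Li92]. The second is an induction controlling the cusps, where a volume-contracting flow gives no information.

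### Organization of the paper

Section 2 collects background. In §3 we bound the growth of groups without commuting transvections. In §4 we deduce that their high-dimensional homology comes from the Borel–Serre boundary, and in §5 we bound the contribution of that boundary. The results above are proved in §6.

## 2. Homological dimension and transvections

Throughout, we put
$$\beta(n)=\tfrac9{20}n^2+2n .$$

### 2.1. Homological dimension

The *homological dimension* $\operatorname{hd}(\Lambda)$ is the supremum of the $k$ such that $H_k(\Lambda;W)\neq0$ for some $\mathbb Z\Lambda$-module $W$. We use the following standard facts [Bie81]. It is monotone under passing to subgroups and subadditive in extensions. When finite, it does not change on passing to a subgroup of finite index.

Let $\Gamma_n$ be the kernel of $\mathrm{SL}_n(\mathbb Z)\to\mathrm{SL}_n(\mathbb Z/3)$. It is torsion-free, and $\operatorname{vhd}(\Lambda)=\operatorname{hd}(\Lambda\cap\Gamma_n)$ for $\Lambda<\mathrm{SL}_n(\mathbb Z)$. Suppose that $\Delta<\Gamma_n$ preserves rational subspaces $F'\subset F$. Then it acts on the lattice $(F\cap\mathbb Z^n)/(F'\cap\mathbb Z^n)$, trivially modulo $3$. Hence it acts on $F/F'$ through $\Gamma_{\dim F/F'}$.

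### 2.2. Sparse groups

**Definition 2.1.** A subgroup of $\mathrm{SL}_n(\mathbb Z)$ is *sparse* if no two of its transvections generate a copy of $\mathbb Z^2$.

Subgroups of sparse groups are sparse.

**Theorem 2.2** (Venkataramana [Ven87]; see also [GM15, §2]). *Let $n\geq3$. A Zariski-dense subgroup of $\mathrm{SL}_n(\mathbb Z)$ containing a transvection $u$ and a unipotent element $v$ with $\langle u,v\rangle\cong\mathbb Z^2$ has finite index. In particular, thin subgroups are sparse.*

**Theorem 2.3** (Bass–Milnor–Serre [BMS67], Margulis [Mar91]). *Let $n\geq3$ and let $\Delta$ have finite index in $\mathrm{SL}_n(\mathbb Z)$.*

1. *Every infinite normal subgroup of $\Delta$ has finite index.*
2. *If $H$ is a linear algebraic $\mathbb Q$-group, then every homomorphism $\Delta\to H(\mathbb Q)$ agrees on a finite-index subgroup with a $\mathbb Q$-morphism $\mathrm{SL}_n\to H$.*

The next lemma rests on an observation of Flanders [Fla62]. Given a rational decomposition $\mathbb Q^n=E\oplus E'\oplus E''$, we regard $\operatorname{Hom}(E',E)$ as a space of square-zero matrices. Its dual is $\operatorname{Hom}(E,E')$, via the trace.

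**Lemma 2.4.** *Let $\Lambda$ be sparse. Let $\mathfrak s\subset\operatorname{Hom}(E',E)$ be a subspace such that, for each $Y\in\mathfrak s$, some positive power of $1+Y$ lies in $\Lambda$. Let $r$ be the largest rank of an element of the annihilator $\mathfrak s^\perp$. Then $r\geq\min(\dim E,\dim E')-1$. If $\dim E<\dim E'$, then $r=\dim E$.*

*Proof.* Choose $\xi_0\in\mathfrak s^\perp$ of rank $r$. Every $\xi\in\mathfrak s^\perp$ maps $\ker\xi_0$ into $\operatorname{im}\xi_0$, since otherwise $\xi_0+t\xi$ would have larger rank for small $t\neq0$. Hence $\mathfrak s$ contains $v\otimes\alpha$ for every $v\in\ker\xi_0$ and every linear form $\alpha$ on $E'$ vanishing on $\operatorname{im}\xi_0$.

These $v$ and $\alpha$ range over spaces of dimensions $\dim E-r$ and $\dim E'-r$. If both dimensions were positive and one of them were at least $2$, then $\Lambda$ would not be sparse. So one of them is $0$, or both are $1$. ∎

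## 3. Sparse groups have small growth

Let $G=\mathrm{SL}_n(\mathbb R)$ and $K=\mathrm{SO}(n)$, with $n\geq5$. For $g\in G$, let $\mu(g)=(\mu_1\geq\dots\geq\mu_n)$ be the logarithms of the singular values of $g$. Put
$$\rho(\mu)=\tfrac12\sum_{i<j}(\mu_i-\mu_j)=\sum_{k=1}^{n-1}(\mu_1+\dots+\mu_k),\qquad a=\Big\lfloor\frac{n-1}2\Big\rfloor,\qquad p=\frac{2a(a-1)}{n(n-1)} .$$
Note that $p\to1/2$ as $n\to\infty$. For a lattice, the series below converges only for $s>2$.

**Proposition 3.1.** *If $\Lambda<\mathrm{SL}_n(\mathbb Z)$ is sparse, then $\sum_{\lambda\in\Lambda}e^{-s\rho(\mu(\lambda))}<\infty$ for every $s>2-p$.*

### 3.1. The rank of a unitary representation

Let $\pi$ be a unitary representation of $G$. For disjoint subsets $A,B\subset\{1,\dots,n\}$, consider the abelian group
$$U_{A,B}=1+\operatorname{Hom}(\mathbb R^B,\mathbb R^A).$$
Its characters are $1+Y\mapsto e^{2\pi i\operatorname{tr}(\xi Y)}$, where $\xi\in\operatorname{Hom}(\mathbb R^A,\mathbb R^B)$. Let $P_{A,B}$ be the spectral measure of $\pi|_{U_{A,B}}$, and set
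$$\Pi_{A,B}=P_{A,B}(\{\xi:\operatorname{rank}\xi<a\}).$$
The following lemma is essentially due to Howe and Scaramuzzi [How82, Sca90]. We include a short proof.

**Lemma 3.2.** *The projections $\Pi_{A,B}$ with $|A|,|B|\geq a$ are all equal to a single projection $\Pi$, which commutes with $\pi(G)$.*

*Proof.* Let $A'\subset A$ with $|A'|\geq a$. Then $\Pi_{A',B}-\Pi_{A,B}=P_{A,B}(Z)$, where $Z$ is the set of $\xi$ of rank at least $a$ whose restriction to $\mathbb R^{A'}$ has rank less than $a$.

For each fixed $\xi$, the set of $g\in\mathrm{SL}(\mathbb R^A)$ with $\xi g^{-1}\in Z$ lies in a proper subvariety, so it is Haar-null. If $\nu_v$ is the spectral measure of a vector $v$, then
$$\|P_{A,B}(Z)\pi(g)v\|^2=\nu_v(\{\xi:\xi g^{-1}\in Z\}).$$
By Fubini's theorem this vanishes for almost every $g$, and by continuity it vanishes for $g=1$. Hence $\Pi_{A',B}=\Pi_{A,B}$. The same argument applies to subsets of $B$.

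Since $n\geq2a+1$, a pair with $|A|=|B|=a$ leaves some index unused. By the above, exchanging an unused index with an element of $A$ or of $B$ does not change the projection. Such exchanges connect any two such pairs, so all the projections agree. The common projection commutes with every $\pi(U_{A,B})$, and these groups generate $G$. ∎

### 3.2. Restricting to a rational unipotent orbit

From now on, $\Lambda$ is sparse and $\pi$ is the representation by right translations on $L^2(\Lambda\backslash G)$.

**Lemma 3.3.** *For this representation, $\Pi=0$.*

*Proof.* Suppose not. The range of $\Pi$ is $G$-invariant. By smoothing and translating, we find $F_0$ in this range and $\varphi\in C_c^\infty(G)$ such that the smooth function $F=\pi(\varphi)F_0$ satisfies $F(\Lambda e)\neq0$.

Let $A=\{1,\dots,a\}$, $B=\{a+1,\dots,n\}$ and $U=U_{A,B}$. Write $\Gamma=\mathrm{SL}_n(\mathbb Z)$, $\Gamma_U=\Gamma\cap U$ and $\Lambda_U=\Lambda\cap U$. Define $h(u)=F(\Lambda u)$ on the abelian group $\Lambda_U\backslash U$.

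We first show that $h$ is square-integrable. Let $\Omega$ be the support of $\varphi$, and choose a compact set $\Omega'\subset U$ with $U=\Gamma_U\Omega'$. The Cauchy–Schwarz inequality and the injectivity of $\Lambda_U\backslash\Gamma_U\to\Lambda\backslash\Gamma$ give
$$\int_{\Lambda_U\backslash U}|h|^2\leq C\sum_{\gamma\in\Lambda\backslash\Gamma}\int_{\Omega'\Omega}|F_0(\Lambda\gamma g)|^2\,dg\leq C'\|F_0\|^2 .$$
The last inequality holds because the $\Gamma$-translates of a compact set overlap with bounded multiplicity.

Let $\mathfrak s$ be the rational span of $\{u-1:u\in\Lambda_U\}$. Since $|A|<|B|$, Lemma 2.4 provides $\xi_0\in\mathfrak s^\perp$ of rank $a$. Choose an $a\times a$ minor $Q$ with $Q(\xi_0)\neq0$.

The spectral measure of $F$ is concentrated on $\{Q=0\}$. So the constant-coefficient differential operator along $U$ with symbol $Q$ annihilates $F$, and hence annihilates $h$. Thus $Q\widehat h=0$ almost everywhere on the dual group of $\Lambda_U\backslash U$.

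This dual group is a countable union of cosets of $\mathfrak s^\perp\otimes\mathbb R$, and its Haar measure is Lebesgue measure on each coset. The polynomial $Q$ does not vanish identically on any coset, because $t\mapsto Q(\xi+t\xi_0)$ has leading coefficient $Q(\xi_0)$. Therefore $\widehat h=0$. This contradicts the continuity of $h$ and the fact that $h(e)\neq0$. ∎

### 3.3. Proof of Proposition 3.1

Let $A$ and $B$ be disjoint, with $|A|=|B|=a$. By Lemma 3.3, the measure $P_{A,B}$ is concentrated on invertible matrices. As an $\mathrm{SL}(\mathbb R^A)$-space, these form the product $\mathrm{SL}(\mathbb R^A)\times\mathbb R^\times$, with trivial action on the second factor. By Mackey's imprimitivity theorem, the restriction of $\pi$ to $\mathrm{SL}(\mathbb R^A)$ is a multiple of the regular representation. The same holds for $B$.

Let $Q_A$ be the projection onto the $\mathrm{SO}(\mathbb R^A)$-invariant vectors. By [CHH88], for $g\in\mathrm{SL}(\mathbb R^A)$ we have $\|Q_A\pi(g)Q_A\|\leq\Xi(g)$, where $\Xi$ is the Harish-Chandra function of $\mathrm{SL}_a(\mathbb R)$.

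Given $\mu=(\mu_1\geq\dots\geq\mu_n)$, write $\exp\mu=g_Ag_Bz$. Here $g_A\in\mathrm{SL}(\mathbb R^A)$ and $g_B\in\mathrm{SL}(\mathbb R^B)$ are diagonal, and $z$ commutes with both groups. If $F$ is $K$-invariant, then
$$|\langle\pi(\exp\mu)F,F\rangle|=|\langle Q_A\pi(g_A)Q_A\;Q_B\pi(g_B)Q_B\;\pi(z)F,F\rangle|\leq\Xi(g_A)\,\Xi(g_B)\,\|F\|^2 .$$
For each $\varepsilon>0$, Harish-Chandra's estimate gives $\Xi(g_A)\leq C_\varepsilon e^{-(1-\varepsilon)\rho_A(\mu)}$, where
$$\rho_A(\mu)=\tfrac12\sum_{i<j,\ i,j\in A}(\mu_i-\mu_j).$$

If $(A,B)$ is chosen uniformly at random, two given indices lie both in $A$ or both in $B$ with probability $p$. So for each $\mu$, some choice satisfies $\rho_A(\mu)+\rho_B(\mu)\geq p\,\rho(\mu)$. Consequently
$$|\langle\pi(g)F,F\rangle|\leq C_\varepsilon^2\,e^{-(1-\varepsilon)p\,\rho(\mu(g))}\,\|F\|^2\qquad(g\in G).$$
In Cartan coordinates, Haar measure has density at most a constant times $e^{2\rho(\mu)}$. Hence, for $s>2-p$,
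$$\int_G\langle\pi(g)F,F\rangle\,e^{-s\rho(\mu(g))}\,dg<\infty .$$

Now take $F(\Lambda g)=\sum_\lambda\psi(\lambda g)$, where $\psi\in C_c(G)$ is nonnegative, nonzero and right $K$-invariant. Unfolding turns the integral into
$$\sum_{\lambda\in\Lambda}\iint\psi(g)\psi(g')\,e^{-s\rho(\mu(g^{-1}\lambda g'))}\,dg\,dg' .$$
On the support of the integrand, $\rho(\mu(g^{-1}\lambda g'))-\rho(\mu(\lambda))$ is uniformly bounded. The proposition follows. ∎

## 4. Cycles of large dimension can be pushed into the cusps

The simplices $\sigma$ of the rational Tits building are the nonempty flags of proper nonzero subspaces of $\mathbb Q^n$. We write $\Lambda_\sigma$ for the stabilizer of $\sigma$ in $\Lambda$. This section proves the following.

**Proposition 4.1.** *Let $n>50$ and let $\Lambda<\Gamma_n$ be sparse. Then*
$$\operatorname{hd}(\Lambda)\leq\max\Big\{\beta(n),\ \max_\sigma\big(\dim\sigma+\operatorname{hd}(\Lambda_\sigma)\big)\Big\}.$$

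### 4.1. An averaged Busemann function

Let $X=G/K$, with base point $o$. We identify $T_oX$ with the traceless symmetric matrices, normed by $|Y|^2=\operatorname{tr}Y^2$.

Consider the list of $\dim X$ numbers consisting of $n-1$ zeros and the numbers $j-i$ for $1\leq i<j\leq n$. Let $\tau_k$ be the sum of the $k$ smallest. The sum of the whole list is $2|\rho|^2$, where
$$|\rho|^2=\frac{n(n^2-1)}{12}.$$

**Lemma 4.2.** *There is a smooth function $f$ on $X$, with bounded covariant derivatives of every positive order, such that:*

1. *$f(go)-\rho(\mu(g))$ is bounded on $G$;*
2. *$|\nabla f|\leq|\rho|$;*
3. *$\operatorname{tr}(\operatorname{Hess}f|_V)\geq\tau_k$ for every tangent $k$-plane $V$.*

*Proof.* Define
$$b(go)=\sum_{k=1}^{n-1}\log\|g^{-1}e_1\wedge\dots\wedge g^{-1}e_k\|.$$
The upper triangular group acts transitively on $X$ and changes $b$ only by additive constants. So it suffices to compute the derivatives of $b$ at $o$.

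For $g=\exp(tY)$, the $k$-th summand is half the logarithm of the leading $k\times k$ minor of $e^{-2tY}$. It therefore equals
$$-t\sum_{i\leq k}Y_{ii}+t^2\sum_{i\leq k<j}Y_{ij}^2+O(t^3).$$
Summing over $k$ gives $|\nabla b|=|\rho|$ and $\operatorname{Hess}b(Y,Y)=2\sum_{i<j}(j-i)Y_{ij}^2$. The eigenvalues of $\operatorname{Hess}b$ are thus the numbers in the list above.

Hence $b$ satisfies (2) and (3) and has bounded derivatives. These properties pass to the average $f(x)=\int_Kb(\kappa x)\,d\kappa$.

For (1), write $g^{-1}=\kappa_1\exp(\mu')\kappa_2$ with $\mu'=\mu(g^{-1})$. For $\kappa\in K$, the norm of $g^{-1}\kappa e_1\wedge\dots\wedge g^{-1}\kappa e_k$ is at most $e^{\mu_1'+\dots+\mu_k'}$. It is at least this number times $|m_k(\kappa_2\kappa)|$, where $m_k$ is the leading $k\times k$ minor. Since $\log|m_k|$ is integrable on $K$ and $\rho(\mu')=\rho(\mu(g))$, we obtain (1). ∎

**Lemma 4.3.** *If $\beta(n)<k\leq\dim X$, then $\tau_k>(2-p)|\rho|^2$.*

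*Proof.* We must show that the sum $\Sigma$ of the $d=\dim X-k$ largest numbers in the list is less than $p|\rho|^2$. We have $d<n^2/20-3n/2$.

For $1\leq r<n$, the number $n-r$ occurs $r$ times in the list. Comparing each number with $2n/3$, we get
$$\Sigma\leq\frac{2n}3\,d+\sum_{1\leq r\leq n/3}r\Big(\frac n3-r\Big)<\frac{n^3}{30}-n^2+\frac{n^3}{162}+\frac{n^2}{36}<\frac{n^3-5n^2}{24}.$$
Here we bounded the sum by the corresponding integral plus the maximum of the integrand, and used $\frac1{30}+\frac1{162}=\frac{16}{405}<\frac1{24}$.

On the other hand,
$$p|\rho|^2=\frac{a(a-1)(n+1)}6\geq\frac{(n-2)(n-4)(n+1)}{24}>\frac{n^3-5n^2}{24}.\qquad ∎$$

### 4.2. Deforming small sets

Let $M=\Gamma_n\backslash X$, and let $\overline M$ be its Borel–Serre compactification. Fix an open collar $\mathcal C$ of $\partial\overline M$ and a smooth, locally finite triangulation of $M$. Let $M_\infty$ be the subcomplex formed by the closed simplices contained in $\mathcal C$. Only finitely many simplices do not belong to $M_\infty$.

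We need the following form of the Federer–Fleming deformation theorem [FF60]. Here $M^{(k-1)}$ denotes the $(k-1)$-skeleton.

**Lemma 4.4.** *For each $k\geq 1$ there is $\varepsilon>0$ with the following property. If $Z\subset M$ is compact and has $k$-dimensional Hausdorff measure less than $\varepsilon$, then the inclusion $Z\to M$ is homotopic to a map into $M_\infty\cup M^{(k-1)}$.*

*Proof.* Treat the finitely many simplices of dimension at least $k$ outside $M_\infty$, in order of decreasing dimension. In each one, project the current image of $Z$ radially to the boundary, from an interior point not in that image.

In a simplex of dimension greater than $k$, the function $|z-c|^{-k}$ is locally integrable in the centre $c$. Averaging over $c$ shows that we can choose a centre for which the $k$-dimensional measure grows by at most a fixed factor. If $\varepsilon$ is small enough, then at the last stage the image covers no $k$-simplex outside $M_\infty$, so a centre exists there too. ∎

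### 4.3. Proof of Proposition 4.1

Let $W$ be a $\mathbb Z\Lambda$-module, and let $k$ be an integer larger than the right-hand side in Proposition 4.1. We show that $H_k(N;W)=0$, where $N=\Lambda\backslash X$. We may assume that $k\leq\dim X$.

By Lemma 4.3, we can choose $s>2-p$ with $\tau_k>s|\rho|^2$. Put $f_\lambda(x)=f(\lambda x)$ and
$$\Phi=-\log\sum_{\lambda\in\Lambda}e^{-sf_\lambda}.$$
By Proposition 3.1 and Lemma 4.2, the series and its derivatives converge locally uniformly. So $\Phi$ is a smooth function on $N$.

The weights $w_\lambda=e^{\Phi-sf_\lambda}$ sum to $1$, and
$$d\Phi=s\sum_\lambda w_\lambda\,df_\lambda,\qquad\operatorname{Hess}\Phi=\sum_\lambda w_\lambda\big(s\operatorname{Hess}f_\lambda-s^2\,df_\lambda\otimes df_\lambda\big)+d\Phi\otimes d\Phi .$$
Thus $\nabla\Phi$ is bounded. Moreover, the trace of $\operatorname{Hess}\Phi$ on every tangent $k$-plane is at least
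$$c=s(\tau_k-s|\rho|^2)>0.$$
By the first variation formula, the flow of $-\nabla\Phi$, which is complete, multiplies $k$-dimensional volumes by at most $e^{-ct}$ in time $t$; see [CMW23, Thm. 1.1].

Represent a class in $H_k(N;W)$ by a smooth singular cycle. After flowing for long enough, its finitely many simplices have total volume less than $\varepsilon$. Apply Lemma 4.4 to the image of its support in $M$, and lift the homotopy to $N$.

The class then comes from $H_k(N_\infty\cup N^{(k-1)};W)$, where $N_\infty$ is the preimage of $M_\infty$. The pair $(N_\infty\cup N^{(k-1)},N_\infty)$ has no cells of dimension $k$, so the class comes from $H_k(N_\infty;W)$. Retracting the collar, we see that it comes from $H_k(\partial\overline N;W)$, where $\overline N$ is the corresponding cover of $\overline M$.

By [BS73], the Borel–Serre boundary of $X$ is covered by contractible closed faces. Their nonempty intersections are contractible, and the nerve of the cover is the rational Tits building. This gives a spectral sequence
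$$E^1_{i,j}=\bigoplus_{\substack{\sigma\bmod\Lambda\\ \dim\sigma=i}}H_j(\Lambda_\sigma;W)\ \Longrightarrow\ H_{i+j}(\partial\overline N;W).$$
By the choice of $k$, all terms with $i+j=k$ vanish. Hence the class is zero. ∎

## 5. Sparse groups preserving a flag

This section provides the inductive step.

**Proposition 5.1.** *Suppose that, for every $n'<n$, all sparse subgroups of $\Gamma_{n'}$ have homological dimension at most $\beta(n')$. If $\Delta<\Gamma_n$ is sparse and preserves a flag $\sigma$, then*
$$\dim\sigma+\operatorname{hd}(\Delta)\leq\beta(n).$$

### 5.1. Block decomposition

After passing to a subgroup of finite index, we may assume that the Zariski-closure $H$ of $\Delta$ is connected. Let $H=R\rtimes L$ be a Levi decomposition over $\mathbb Q$, where $R$ is the unipotent radical. Choose a decomposition
$$\mathbb Q^n=E_1\oplus\dots\oplus E_\ell$$
into irreducible $L$-modules such that each partial sum $E_1\oplus\dots\oplus E_j$ is $H$-invariant.

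Since $\Delta$ preserves $\sigma$, we have $\ell\geq\dim\sigma+2$. In particular, $n_j=\dim E_j<n$. The image $\overline\Delta$ of $\Delta$ in $L$ is Zariski-dense in $L$. By §2.1, it lies in $\prod_j\Gamma_{n_j}$ after a choice of bases.

The group $\Delta\cap R$ is a lattice in its Zariski-closure $R'$, which is a unipotent normal $\mathbb Q$-subgroup of $H$. Let $\mathfrak r$ be the rational Lie algebra of $R'$. Then $\operatorname{hd}(\Delta\cap R)=\dim\mathfrak r$, and every element of $R'(\mathbb Q)$ has a positive power in $\Delta$.

Let $H_j\subset\mathrm{SL}(E_j)$ be the image of $L$. Call the index $j$ *full* if $n_j\geq3$ and $H_j=\mathrm{SL}(E_j)$. In that case exactly one almost simple factor $S_j$ of $L$ acts nontrivially on $E_j$. Since $\mathrm{SL}(E_j)$ is simply connected, $S_j\to\mathrm{SL}(E_j)$ is an isomorphism.

Call a full index $j$ *isolated* if $S_j$ acts trivially on all the other summands. Let $I$ be the set of isolated indices and $J$ its complement. Put
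$$T=\bigoplus_{j\in J}E_j,\qquad m=\dim T .$$
Then $L=L_0\times\prod_{i\in I}S_i$, where $L_0$ is the image of $L$ in $\mathrm{GL}(T)$.

Let $\Delta_0$ be the image of $\overline\Delta$ in $L_0$. For $I'\subset I$, let $D_{I'}=\overline\Delta\cap\prod_{i\in I'}S_i$. Then
$$\operatorname{hd}(\Delta)\leq\operatorname{hd}(D_I)+\operatorname{hd}(\Delta_0)+\dim\mathfrak r. \tag{5.1}$$
We estimate the three terms in turn.

### 5.2. The isolated blocks

**Lemma 5.2.** *We have $\operatorname{hd}(D_I)\leq\sum_{i\in I}\beta(n_i)$.*

*Proof.* We claim that for every nonempty $I'\subset I$, there is $i\in I'$ such that the image of $D_{I'}$ in $S_i$ has infinite index in $\Gamma_{n_i}$.

Grant the claim. That image is torsion-free and is normalized by a Zariski-dense subgroup of $S_i$. So it is trivial or thin, and in either case it is sparse by Theorem 2.2. The kernel of the projection is $D_{I'\smallsetminus\{i\}}$. The hypothesis of Proposition 5.1 then gives
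$$\operatorname{hd}(D_{I'})\leq\operatorname{hd}(D_{I'\smallsetminus\{i\}})+\beta(n_i),$$
and the lemma follows by induction on $|I'|$.

Suppose that the claim fails for $I'$. Choose a minimal $I''\subset I'$ such that $D=D_{I''}$ is nontrivial, and choose $i\in I''$. By minimality, $D$ projects injectively to $S_i$. Its image is an infinite normal subgroup of the image of $D_{I'}$, so it has finite index in $\Gamma_{n_i}$ by Theorem 2.3(1).

Now $D$ is a subgroup of $\overline\Delta\cong\Delta/(\Delta\cap R)$, which embeds in $(H/R')(\mathbb Q)$. By Theorem 2.3(2), this embedding of $D$ agrees on a finite-index subgroup with a $\mathbb Q$-morphism
$$\phi:\mathrm{SL}(E_i)\to H/R'.$$

The image of $\phi$ projects in $L$ onto the identity component of the Zariski-closure of $D$. This is a normal subgroup of $L$, since $D$ is normal in $\overline\Delta$. It is almost simple and acts nontrivially on $E_i$, so it equals $S_i$.

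The preimage in $H$ of the image of $\phi$ is therefore $R'\rtimes S'$, where $S'$ is a Levi $\mathbb Q$-subgroup of $R\rtimes S_i$. In particular, $S'$ is conjugate to $S_i$ under $R(\mathbb Q)$.

The group $\Delta\cap(R'\rtimes S')$ contains a lattice of $R'$ and projects onto an arithmetic subgroup of the quotient. So it has finite index in the integer points of $R'\rtimes S'$, and hence contains an arithmetic subgroup of $S'$. But $S'$ is the special linear group of a rational subspace of dimension at least $3$, acting trivially on a rational complement. This contradicts the sparseness of $\Delta$. ∎

### 5.3. The remaining blocks

We use a standard consequence of Dynkin's classification [Dyn57]: a proper connected irreducible subgroup of $\mathrm{SL}_q(\mathbb C)$ has dimension at most $q(q+1)/2$.

**Lemma 5.3.** *We have $\operatorname{hd}(\Delta_0)+|J|\leq\frac14\sum_{j\in J}n_j^2+\frac54m$.*

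*Proof.* We first check that $\dim H_j\leq n_j(n_j+1)/2$ whenever $j$ is not full. This is clear if $n_j\leq2$. If $n_j\geq 3$ and $E_j\otimes\mathbb C$ is irreducible, it is the fact just quoted. Otherwise $E_j\otimes\mathbb C$ is a sum of at least two irreducible modules of equal dimension, and $\dim H_j\leq n_j^2/2$.

Let $L_1$ be the identity component of the subgroup of $L_0$ acting trivially on all the non-full summands. It is a product of some of the factors $S_j$. Each of these factors acts nontrivially on at least two full summands of $T$, all of the same dimension, and distinct factors act on distinct summands. Hence $\dim L_1$ is at most half the sum of $n_j^2$ over the full $j\in J$.

It follows that
$$\dim L_0\leq\tfrac12\sum_{j\in J}n_j(n_j+1),\qquad\operatorname{rank}L_0\leq m-|J|.$$
The group $\Delta_0$ is torsion-free and discrete in $L_0(\mathbb R)$. It therefore acts freely and properly on the symmetric space of $L_0(\mathbb R)$, whose dimension is at most $\frac12(\dim L_0+\operatorname{rank}L_0)$. Thus
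$$\operatorname{hd}(\Delta_0)+|J|\leq\tfrac14\sum_{j\in J}n_j^2+\tfrac34m+\tfrac12|J|,$$
and $|J|\leq m$. ∎

### 5.4. The unipotent part

**Lemma 5.4.** *We have $\dim\mathfrak r+\frac14\sum_{j\in J}n_j^2\leq\frac7{16}m^2+\frac34m$.*

*Proof.* We first show that $\mathfrak r\subset\operatorname{End}(T)$. Let $i\in I$, and let $E_i'$ be the sum of the other summands. Elements of $\mathfrak r$ are strictly block upper triangular. So $\mathfrak r$ is an $S_i$-submodule of
$$\operatorname{Hom}(E_i',E_i)\oplus\operatorname{Hom}(E_i,E_i')\oplus\operatorname{End}(E_i').$$
These three modules are isotypic, of distinct types. A nonzero submodule of the first contains $E_i\otimes\alpha$ for some linear form $\alpha\neq0$. A nonzero submodule of the second contains $v\otimes E_i^*$ for some vector $v\neq0$. Either possibility contradicts sparseness. So $\mathfrak r\subset\operatorname{End}(E_i')$ for every $i\in I$, as claimed.

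We may now assume that $m>0$. Let $c$ be the codimension of $\mathfrak r$ in the space of strictly block upper triangular endomorphisms of $T$. That space has dimension $\frac12(m^2-\sum_Jn_j^2)$. It therefore suffices to prove that
$$c+\tfrac14\sum_{j\in J}n_j^2\geq\frac{m^2}{16}-\frac{3m}4. \tag{5.2}$$

Let $T_1$ be the shortest initial sum of blocks of $T$ of dimension at least $m/8$, and let $T_3$ be the shortest such final sum. If they overlap, they share a block of dimension greater than $3m/4$, and (5.2) holds.

Otherwise write $T=T_1\oplus T_2\oplus T_3$, and put $y=\dim T_2$. Let $q$ and $q'$ be the dimensions of the last block of $T_1$ and of the first block of $T_3$. Then
$$\tfrac34m-q-q'\leq y\leq\tfrac34m .$$

Consider the two-step nilpotent Lie algebra
$$\mathfrak n=\operatorname{Hom}(T_2,T_1)\oplus\operatorname{Hom}(T_3,T_2)\oplus\operatorname{Hom}(T_3,T_1).$$
Let $\mathfrak v$ be the projection of $\mathfrak r\cap\mathfrak n$ to the first two summands. It has codimension at most $c$ there. Let $\mathfrak s=\mathfrak r\cap\operatorname{Hom}(T_3,T_1)$. By Lemma 2.4, there is $\xi\in\mathfrak s^\perp$ of rank $r\geq m/8-1$.

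On the first two summands of $\mathfrak n$, the alternating form
$$\big((Y,Z),(Y',Z')\big)\longmapsto\operatorname{tr}\big(\xi(YZ'-Y'Z)\big)$$
has rank $2yr$. It vanishes on $\mathfrak v$, because $\mathfrak r$ is a Lie algebra. An isotropic subspace has codimension at least half the rank, so
$$c\geq yr\geq\frac{ym}8-\frac{3m}4 .$$

Put $t=q+q'$. Then $\frac14\sum_Jn_j^2\geq t^2/8$. Hence the left side of (5.2) is at least
$$\frac m8\Big(\frac{3m}4-t\Big)+\frac{t^2}8-\frac{3m}4=\frac{m^2}{16}+\frac18\Big(t-\frac m2\Big)^2-\frac{3m}4 .$$
This proves (5.2). ∎

### 5.5. Proof of Proposition 5.1

We have $\dim\sigma\leq|I|+|J|-2$. By (5.1) and Lemmas 5.2–5.4,
$$\dim\sigma+\operatorname{hd}(\Delta)\leq\sum_{i\in I}\beta(n_i)+\tfrac7{16}m^2+2m+|I|-2\leq\tfrac9{20}\Big(m^2+\sum_{i\in I}n_i^2\Big)+2n+|I|-2 .$$
Since $n_i\geq3$ for $i\in I$, we have
$$n^2-m^2-\sum_{i\in I}n_i^2\geq9|I|(|I|-1).$$
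As $\frac{81}{20}|I|(|I|-1)\geq|I|-2$, the right-hand side above is at most $\beta(n)$. ∎

## 6. Proof of Theorem 1.1

*Proof of Theorem 1.1.* It suffices to show that every sparse $\Lambda<\Gamma_n$ satisfies $\operatorname{hd}(\Lambda)\leq\beta(n)$. We argue by induction on $n$.

For $n\leq50$ we have $\operatorname{hd}(\Lambda)\leq n(n-1)/2\leq\beta(n)$.

Let $n>50$. Each stabilizer $\Lambda_\sigma$ is sparse, so Proposition 5.1 gives $\dim\sigma+\operatorname{hd}(\Lambda_\sigma)\leq\beta(n)$. Proposition 4.1 now gives $\operatorname{hd}(\Lambda)\leq\beta(n)$. ∎

*Proof of Theorem 1.2.* If $\Lambda$ has infinite index, then it is sparse by Theorem 2.2, and Theorem 1.1 applies. ∎

*Proof of Corollary 1.3.* In case (1), the group $\Lambda$ is sparse. In case (2), it is a Poincaré duality group. Torsion-free subgroups of finite index in $\mathrm{SL}_n(\mathbb Z)$ are not, since their dualizing module is the Steinberg module, which has infinite rank [BS73]. So $\Lambda$ has infinite index, and Theorem 1.2 applies. ∎
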